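\documentclass[11pt, leqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\renewcommand{\L}{{\mathcal L}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\gfr}{{\mathfrak g}}
\newcommand{\nfr}{{\mathfrak n}}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\pos}{{\rm pos}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\sst}{{\rm ss}}
\newcommand{\ti}{\tilde}

\begin{document}

\title[Effective non-vanishing]{Effective non-vanishing for tensor invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

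Let $G$ be a simply connected semi-simple group over $\C$, and let $\lambda=(\lambda_1,\ldots,\lambda_n)$ be a sequence of dominant weights. The question whether
\begin{equation*}
V(\lambda)=V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)
\end{equation*}
contains a non-zero invariant vector has been studied from several sides. We recall three of them.

The first is the saturation problem. Whether $V(N\lambda)^G\neq 0$ for {\it some} $N\geq 1$ is decided by finitely many linear inequalities. Assuming these inequalities, and assuming that $\sum\lambda_i$ lies in the root lattice $Q$, one asks which $N$ will do. For $SL_r$ one can take $N=1$, by the theorem of Knutson and Tao [K-T], see also [D-W], [Be]. For $Sp_4$ one cannot.

The second is geometric. The dual of $V(N\lambda)$ is the space of sections of the $N$-th power of an ample line bundle $\L_\lambda$ on a product of partial flag varieties $X_\lambda=\prod G/P_{\lambda_i}$. The inequalities express that the quotient
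\begin{equation*}
M_\lambda=X_\lambda^{\sst}/\!/G
\end{equation*}
is non-empty. If $\L_\lambda$ descends to $M_\lambda$, one is asking whether an ample line bundle on a variety of Fano type has a section. This is predicted by the effective non-vanishing conjecture of Ambro and Kawamata ([A1], [Ka], Conj.~2.1). The conjecture states that a nef Cartier divisor $H$ on a projective klt pair $(M,\Delta)$ has a non-zero section as soon as $H-(K_M+\Delta)$ is nef and big.

The third is a refinement which goes back to Kostant and Kumar [Ku1]. One replaces $V(\lambda)$ by the submodule spanned by those products of highest weight vectors whose flags are in special position. Let $\B=G/B$, let $W$ be the Weyl group, and write $\pos(x,x')\in W$ for the relative position of two flags. For $u=(u_1,\ldots,u_{n-1})\in W^{n-1}$ put
\begin{equation*}
Z_u=\{(x_1,\ldots,x_n)\in\B^n\mid \pos(x_i,x_{i+1})\leq u_i\ \text{ for } 1\leq i<n\}\ .
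\end{equation*}
Each flag $x_i$ determines a line in $V(\lambda_i)$. We let $K(\lambda,u)\subset V(\lambda)$ be the span of the tensor products of these lines, for $x\in Z_u$. If all $u_i$ are equal to the longest element $w_0$, then $K(\lambda,u)=V(\lambda)$.

In this paper we show that in all three situations the existence of an invariant can be guaranteed by looking at the stabilizer of a single point. We begin with the geometric statements.

\begin{thm}\label{A}
Suppose that $M_\lambda$ is non-empty and that $\L_\lambda$ descends to $M_\lambda$. Then $V(\lambda)^G\neq 0$.
\end{thm}

By Kempf's lemma ([D-N], Thm.~2.3), descent means that the stabilizer of each point with closed orbit in $X^{\sst}_\lambda$ acts trivially on the fiber of $\L_\lambda$. Conditions on the weights which ensure descent were given by Kumar [Ku2] for quotients by a maximal torus, and by Bushek [Bu] for triples of flags. That elements of finite order should govern saturation was suggested by Knutson and Tao, comp.~Corollary \ref{KT} below.

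\begin{thm}\label{B}
Every nef line bundle on a non-empty quotient $M_\lambda$ has a non-zero section. In particular, the conjecture of Ambro and Kawamata holds for $(M_\lambda,\Delta)$, for every klt boundary $\Delta$.
\end{thm}

The conjecture is known for surfaces and for minimal threefolds [Ka], and for certain classes in higher dimension, such as quasi-smooth Fano weighted complete intersections [PST]. For $G=SL_r$, Theorem \ref{A} follows from [K-T]. We are not aware of an earlier proof of Theorem \ref{A} or Theorem \ref{B} for a general $G$.

Theorem \ref{A} is a special case of the following statement, in which no descent is assumed.

\begin{thm}\label{C}
Suppose that $K(N\lambda,u)^G\neq 0$ for some $N\geq 1$. Then the image of $Z_u$ in $X_\lambda$ contains a semistable point $x$, with closed orbit in $X_\lambda^{\sst}$, which has the following property. For every $m\geq 1$, there is an invariant section of $\L_\lambda^m$ on $X_\lambda$ which does not vanish at $x$ if and only if the stabilizer $G_x$ acts trivially on the fiber of $\L^m_\lambda$ at $x$.
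\end{thm}

This allows us to solve the saturation problem for the family of modules $K(\lambda,u)$ in every type. Let $G$ be simple, write the highest root as $\ti\alpha=\sum_{j=1}^r m_j\alpha_j$, and put $m_0=1$. Let $k_G$ be the least common multiple of the $m_j$. It is $1$ in type $A$, it is $2$ in types $B$, $C$, $D$, and it is $6$, $12$, $6$, $12$, $60$ in types $G_2$, $F_4$, $E_6$, $E_7$, $E_8$.

\begin{thm}\label{D}
Let $G$ be simple.

a) Suppose that $\sum\lambda_i\in Q$ and that $K(N\lambda,u)^G\neq 0$ for some $N\geq 1$. Then $K(m_j\lambda,u)^G\neq 0$ for some $j$ with $0\leq j\leq r$, and $K(k_G\lambda,u)^G\neq 0$.

b) For each $j$ there are a triple $\lambda$ of regular dominant weights with $\sum\lambda_i\in Q$, and $u\in W^2$, such that $K(N\lambda,u)^G\neq 0$ if and only if $m_j$ divides $N$.

Hence the saturation factors for the family of all modules $K(\lambda,u)$ are exactly the multiples of $k_G$.
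\end{thm}

For $n=3$ and $u=(w,w_0)$ we have $K(\lambda,u)=K(\lambda_1,w,\lambda_2)\otimes V(\lambda_3)$, where $K(\lambda_1,w,\lambda_2)$ is the Kostant-Kumar module, generated by the product $v_{\lambda_1}\otimes v_{w\lambda_2}$ of two extremal vectors. In type $A$ its multiplicities are the refined Littlewood-Richardson coefficients. Kushwaha, Raghavan and Viswanath [KRV] raised the saturation problem for these, and solved it for permutations $w$ built from $312$-avoiding and $231$-avoiding blocks. Part a) gives saturation for all $w$.

For the full tensor product, Kapovich and Millson [K-M2] proved that $k_G^2$ is a saturation factor; the factor $k_G$ appears in [KLM] for the spherical Hecke algebra. The factor $2$ is known for $G_2$ [K-M1] and for the classical groups ([B-K], [S], [H-S]), and the factor $1$ has recently been obtained for the even spin groups [O]. Kapovich and Millson conjecture that $1$ is a saturation factor for the full tensor product whenever $G$ is simply laced [K-M1]. We do not prove this conjecture for $E_6$, $E_7$, $E_8$. By part b), its extension to the modules $K(\lambda,u)$ is false in types $D$ and $E$.

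A few words on the proofs. The closed chains of flags in which two consecutive members fail to be opposite form an anticanonical divisor. This divisor is familiar from the work of Goncharov and Shen [G-S]. We show that it is log canonical on the stable locus, and that its minimal log canonical centers there are single orbits. In the affine cone over $M_\lambda$, such an orbit gives a monomial curve whose exponents are the degrees of the invariants which do not vanish on the orbit. By a theorem of Ambro and of Koll\'ar and Kov\'acs this curve is seminormal, and so its semigroup has no gaps. Producing sections on a minimal log canonical center is the standard approach to non-vanishing ([A1], [Ka]); what is special here is that the center is a point. Strictly semistable points are avoided by adding auxiliary flags of small weight to the chain.

The paper is organized as follows. In section \ref{chains} we study the Bruhat strata in the variety of closed chains. In section \ref{cones} we pass to the quotient and to the cone over it. Theorems \ref{A}, \ref{B} and \ref{C} are proved in section \ref{proofs}. Section \ref{stab} contains the bound on stabilizers which gives Theorem \ref{D} a), and section \ref{examples} contains the examples for Theorem \ref{D} b).

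\section{Closed chains of flags}\label{chains}

\subsection{} We fix a maximal torus $T\subset B$. The roots in $B$ are the positive ones, and $\rho$ is their half sum. We write $\pos(gB,g'B)=w$ if $g^{-1}g'\in BwB$. For a weight $\mu$, let $\L(\mu)$ be the $G$-equivariant line bundle on $\B$ on whose fiber at $wB$ the torus acts by $-w\mu$. Thus $H^0(\B,\L(\mu))=V(\mu)^*$ for $\mu$ dominant, and $\omega_\B=\L(-2\rho)$. For $x\in \B$ let $\nfr(x)\subset\gfr$ be the nilradical of the corresponding Borel subalgebra. The Killing form identifies it with the cotangent space at $x$.

We use the terminology of [Ko-M] for pairs, and abbreviate log canonical to lc. An lc center of an lc pair is the center of a divisor of log discrepancy $0$. It is convenient to count the variety itself as an lc center.

Fix $p\geq 3$ and put $X=\B^p$, with indices taken modulo $p$. For $v\in W^p$ let
\begin{equation*}
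X_v=\{x\in X\mid \pos(x_i,x_{i+1})=v_i\ \text{ for all } i\}\ ,
\end{equation*}
and let $X_{\leq v}$ be the closed subset defined by the inequalities $\pos(x_i,x_{i+1})\leq v_i$. Let $D$ be the reduced divisor complementary to $X_{(w_0,\ldots,w_0)}$. The complement of the open $G$-orbit in $\B\times\B$ is a divisor of class $\L(\rho)\boxtimes\L(\rho)$, and every index belongs to two consecutive pairs. Hence
\begin{equation}\label{anti}
\omega_X(D)\simeq\O_X\ .
\end{equation}
This isomorphism is equivariant, since $G$ has no non-trivial characters. Finally, let $X^\circ$ be the open subset of $X$ where $\nfr(x_1)\cap\cdots\cap\nfr(x_p)=0$. It contains all points with finite stabilizer.

\subsection{} Let $\partial\B$ be the reduced complement of the open cell $Bw_0B/B$. The following fact is well known, comp.~[KLS] for its counterpart in the theory of Frobenius splitting.

\begin{lemma}\label{BS}
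The pair $(\B^p,\sum_i {\rm pr}_i^*\partial\B)$ is lc, and every product of Schubert varieties is an lc center.
\end{lemma}

\begin{proof}
Let $b:\Sigma\to\B$ be the Bott-Samelson resolution for a reduced word of $w_0$, and $\partial\Sigma$ its boundary, a divisor with simple normal crossings. By [Br-K], Prop.~2.2.2, we have $\omega_\Sigma(\partial\Sigma)\simeq b^*\L(-\rho)$. Also $\omega_\B(\partial\B)\simeq\L(-\rho)$. So the $b$-exceptional divisor $K_\Sigma+\partial\Sigma-b^*(K_\B+\partial\B)$ is principal, and therefore zero. Every Schubert variety is the image of a stratum of $(\Sigma,\partial\Sigma)$, given by a subword. Now take the product of $p$ copies of $b$.
\end{proof}

\begin{prop}\label{lc}
a) The pair $(X^\circ,D)$ is lc. For each $v$, every irreducible component of $X_{\leq v}\cap X^\circ$ is an lc center.

b) The variety $X_v\cap X^\circ$ is smooth and carries a nowhere vanishing $G$-invariant differential form of top degree.
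\end{prop}

\begin{proof}
Consider the two morphisms
\begin{equation*}
X\xleftarrow{\ q\ } G^p\times B^p\xrightarrow{\ h\ }\B^p\ ,\qquad q(g,b)=(g_iB)_i\ ,\quad h(g,b)=(b_ig_i^{-1}g_{i+1}B)_i\ .
\end{equation*}
The morphism $q$ is smooth and surjective. We claim that $h$ is smooth at $(g,b)$ if $x=q(g,b)$ lies in $X^\circ$. Take a covector at $h(g,b)$ which annihilates the image of $dh$. Translating its $i$-th component by $g_ib_i^{-1}$ gives an element $\xi_i\in\nfr(x_{i+1})$. Varying $b_i$ shows that $\xi_i\in\nfr(x_i)$. Varying $g_i$ shows that $\xi_i=\xi_{i-1}$. Hence all $\xi_i$ are equal to one element of $\bigcap\nfr(x_i)=0$, which proves the claim.

Now $q^{-1}(D)=h^{-1}(\sum{\rm pr}_i^*\partial\B)$, and $q^{-1}(X_{\leq v})$ is the inverse image under $h$ of a product of Schubert varieties. Being lc can be checked after a smooth surjective base change. Under a smooth morphism, the lc centers of the pulled back pair are the components of the inverse images of the lc centers. So a) follows from Lemma \ref{BS}.

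For b), let $O_w\subset\B\times\B$ be the orbit of $(B,wB)$. Its conormal space at $(x,x')$ consists of the pairs $(\xi,-\xi)$ with $\xi\in\nfr(x)\cap\nfr(x')$. The weights of $T$ on $\nfr(B)\cap\nfr(wB)$ add up to $\rho+w\rho$. An equivariant line bundle on $O_w$ is determined by its $T$-weight at $(B,wB)$. So the determinant of the normal bundle of $O_w$ is equivariantly isomorphic to $\L(\rho)\boxtimes\L(\rho)$.

The stratum $X_v$ is the intersection of the inverse images of the $O_{v_i}$ under the projections to consecutive pairs. A linear relation among their conormal spaces again forces $\xi_i=\xi_{i-1}$ for all $i$. Thus the intersection is transversal on $X^\circ$. By adjunction, the canonical bundle of $X_v\cap X^\circ$ is the restriction of $\omega_X\otimes\L(2\rho)^{\boxtimes p}$, and this is equivariantly trivial.
\end{proof}

\subsection{} The next lemma is a weak form of the decomposition of Deodhar [De] and Curtis [C].

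\begin{lemma}\label{unirat}
Every irreducible component of $X_v$ is unirational.
\end{lemma}

\begin{proof}
Let $s_1,\ldots,s_l$ be the concatenation of reduced words for $v_1,\ldots,v_p$. For a sequence $\pi=(\pi_0,\ldots,\pi_k)$ in $W$ with $\pi_0=1$ and $k\leq l$, put
\begin{equation*}
Y_\pi=\{(y_0,\ldots,y_k)\in\B^{k+1}\mid \pos(y_{j-1},y_j)=s_j,\ \ \pos(y_0,y_j)=\pi_j\ \text{ for } 1\leq j\leq k\}\ .
\end{equation*}
Then $X_v$ is the union of the images of the finitely many $Y_\pi$ with $k=l$ and $\pi_l=1$. It suffices to show that each non-empty $Y_\pi$ is irreducible and rational.

For $k=0$ we have $Y_\pi=\B$. Given $Y_\pi$, the flags $y$ with $\pos(y_k,y)\leq s_{k+1}$ form a ${\bf P}^1$-bundle over it. This bundle has two sections, which are either equal or disjoint. One is $y=y_k$. The other is the unique point $z$ of the fiber for which $\pos(y_0,z)$ is the smaller of $\pi_k$ and $\pi_ks_{k+1}$. At all points other than $z$ the relative position is the larger of the two. So each non-empty variety of the next step is either the section $z$ or the complement of the two sections, and we conclude by induction.
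\end{proof}

\section{Quotients and cones}\label{cones}

\subsection{} We first record how a volume form passes to a quotient.

\begin{lemma}\label{descent}
Let $V$ be a smooth irreducible $G$-variety with finite stabilizers which has a good quotient $\pi:V\to Y$. Let $E$ be a reduced $G$-stable divisor on $V$ such that $\omega_V(E)$ has an invariant generator, and let $\Delta$ be the reduced image of $E$.

a) There is a rational form $\eta$ of top degree on $Y$ with ${\rm div}(\eta)=-\Delta$.

b) If $(V,E)$ is lc, then $(Y,\Delta)$ is lc, and the image of an lc center is an lc center.

c) If $E=0$, then $\eta$ is regular on every resolution of $Y$.
\end{lemma}

\begin{proof}
All orbits have the same dimension, so they are closed, and $Y$ is a normal geometric quotient. Contract the invariant generator of $\omega_V(E)$ with the vector fields given by a basis of $\gfr$. The result is invariant and is annihilated by contraction with these vector fields. It is therefore the pullback of a rational form $\eta$ of top degree on $Y$.

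By Luna's slice theorem [L], $Y$ is covered by the images of smooth locally closed subvarieties $S\subset V$ with the following two properties. The morphism $G\times S\to V$ is \'etale. The morphism $\sigma=\pi|_S$ is the quotient by a finite group followed by an \'etale morphism. By the first property, $\sigma^*\eta$ generates $\omega_S(E_S)$, where $E_S=E|_S$. For the same reason, if $(V,E)$ is lc, then $(S,E_S)$ is lc, and its lc centers are the components of the intersections of $S$ with those of $(V,E)$.

Let $F'$ be a prime divisor over $S$, and let $F$ be the prime divisor over $Y$ which it induces, with ramification index $e$. Then
\begin{equation}\label{hurwitz}
\ord_{F'}(\sigma^*\eta)+1=e\cdot(\ord_F(\eta)+1)\ ,
\end{equation}
cf.~the proof of [Ko-M], Prop.~5.20. By the second property, every $F$ over $Y$ arises in this way for a suitable $S$. The left hand side is the log discrepancy of $F'$ with respect to $(S,E_S)$.

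If $F$ is a divisor on $Y$, then $F'$ is a divisor on $S$, and the left hand side is $0$ or $1$ according as $F\subset\Delta$ or not. This gives a). It follows that $\ord_F(\eta)+1$ is the log discrepancy of $F$ with respect to $(Y,\Delta)$, and (\ref{hurwitz}) gives b). If $E=0$, the integer $\ord_F(\eta)+1$ is always positive, which is c).
\end{proof}

\subsection{}\label{U} For the rest of this section, $U\subset X$ is the semistable locus of an ample line bundle. We assume that $U$ is non-empty and that all its points are stable. Then $U\subset X^\circ$, and $M=U/G$ is a normal projective variety.

\begin{prop}\label{vertex}
Suppose that $X_{\leq w}$ meets $U$, where $w\in W^p$. Then $X_{\leq w}\cap U$ contains a $G$-orbit which is an lc center of $(U,D)$.
\end{prop}

\begin{proof}
Choose $v\leq w$ minimal, for the product of the Bruhat orders, such that $X_v$ meets $U$. Then $X_v\cap U=X_{\leq v}\cap U$ is closed in $U$. Let $Z$ be one of its irreducible components. It is $G$-stable, and by Proposition \ref{lc} it is an lc center which is smooth and has a nowhere vanishing invariant form of top degree.

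The quotient $Z/G$ is projective. By Lemma \ref{descent} c), a resolution of $Z/G$ has a non-zero regular form of top degree. By Lemma \ref{unirat}, this resolution is unirational. Hence $Z/G$ is a point.
\end{proof}

\subsection{} We will use the following result of Koll\'ar and Kov\'acs ([K-K], Thm.~1.5); the consequence for seminormality goes back to Ambro [A2].

\smallskip

{\it Let $f:Y\to C$ be a proper surjective morphism with connected fibers between normal varieties. Let $(Y,\Delta)$ be an lc pair, with $\Delta$ effective and $K_Y+\Delta\sim_{\Q}0$. Then $C$, and the reduced image in $C$ of any lc center of $(Y,\Delta)$, have Du Bois singularities. In particular they are seminormal.}

\begin{prop}\label{nogaps}
Let $O\subset U$ be an orbit which is an lc center of $(U,D)$. Let $\L$ be an equivariant line bundle on $U$ such that some positive power of $\L$ is generated by invariant sections. Then the semigroup
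\begin{equation*}
\Gamma=\{m\geq 0\mid \text{some element of $H^0(U,\L^m)^G$ does not vanish on $O$}\}
\end{equation*}
is equal to $d\,\Z_{\geq 0}$ for an integer $d\geq 1$.
\end{prop}

\begin{proof}
Let $\pi:U\to M$ be the quotient morphism, and put
\begin{equation*}
V={\rm Spec}_U\bigoplus_{m\geq 0}\L^m\ ,\qquad Y={\rm Spec}_M\bigoplus_{m\geq 0}(\pi_*\L^m)^G\ ,\qquad A=\bigoplus_{m\geq 0}H^0(U,\L^m)^G\ .
\end{equation*}
Then $Y$ is the good quotient of $V$, and $A=H^0(Y,\O_Y)$.

Choose invariant sections $t_1,\ldots,t_k$ of some $\L^N$, $N\geq 1$, without common zero. Over the open subset of $M$ where $t_j\neq 0$, the sheaf $\bigoplus(\pi_*\L^m)^G$ is generated as an $\O_M[t_j]$-module by its coherent summands with $m<N$. So the morphism $Y\to M\times{\bf A}^k$ is finite, and $Y\to{\bf A}^k$ is proper. By Stein factorization, $A$ is a normal ring of finite type, and $f:Y\to C=\Spec A$ is proper and surjective with connected fibers.

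Let $E\subset V$ be the sum of the zero section and the inverse image of $D$. Then $\omega_V(E)$ is the pullback of $\omega_U(D)$, and so has an invariant generator by (\ref{anti}). Locally on $U$ the pair $(V,E)$ is the product of $(U,D)$ and $({\bf A}^1,0)$. It is therefore lc, and the inverse image $V_O$ of $O$ is an lc center. By Lemma \ref{descent} we obtain an lc pair $(Y,\Delta)$ with $K_Y+\Delta\sim 0$, for which the image $Y_O$ of $V_O$ is an lc center. Hence $f(Y_O)$ is seminormal.

The coordinate ring of $f(Y_O)$ is the image of $A$ under restriction to $V_O$. An invariant function on $V_O$ is determined by its restriction to the line over one point of $O$. With a coordinate $t$ on this line, the image is therefore the ring
\begin{equation*}
R=\bigoplus_{m\in\Gamma}\C\, t^m\ .
\end{equation*}
We have $N\in \Gamma$. Let $d$ be the greatest common divisor of $\Gamma$, so that $\Gamma$ contains all large multiples of $d$. Suppose that some positive multiple of $d$ is not in $\Gamma$, and let $m$ be the largest. Then $t^m$ lies in the field of fractions of $R$ but not in $R$, while its square and its cube lie in $R$. This contradicts seminormality.
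\end{proof}

\section{The proofs of Theorems \ref{A}, \ref{B} and \ref{C}}\label{proofs}

\subsection{}\label{HM} We recall the Hilbert-Mumford criterion for $X=\B^p$ ([MFK], Thm.~2.1). Let $\varpi_1^\vee,\ldots,\varpi_r^\vee$ be the fundamental coweights. For $x\in X$, $z\in\B$ and $1\leq j\leq r$, define a linear form on $p$-tuples of weights by
\begin{equation*}
\ell_{x,z,j}(\theta)=\sum_{i=1}^p\langle \pos(z,x_i)\,\theta_i,\ \varpi_j^\vee\rangle\ .
\end{equation*}
Only finitely many forms occur, and none of them is zero. Let $\theta$ be dominant and $\L_\theta=\boxtimes_i\L(\theta_i)$. Then $x$ is semistable for $\L_\theta$, i.e., its image in $X_\theta$ is semistable, if and only if $\ell_{x,z,j}(\theta)\leq 0$ for all $z$ and $j$. If $\theta$ is regular, then $x$ is stable if and only if all these inequalities are strict.

\begin{lemma}\label{aux}
For some $k\geq 2$ there is a point $y\in\B^k$ which is stable for $\L(\rho)^{\boxtimes k}$.
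\end{lemma}

\begin{proof}
Let $K\subset G$ be a maximal compact subgroup. The moment map of $\L(\rho)$ identifies $\B$ with a coadjoint orbit of $K$. This orbit spans the dual of the Lie algebra, since $\rho$ is non-zero on each simple factor. It is stable under $-1$, since $w_0\rho=-\rho$. Take for $y$ a finite spanning subset together with its negatives. Then the moment map vanishes at $y$, and the stabilizer $K_y$ is the center of $K$. By [K-N], the orbit of $y$ is closed in the semistable locus and $G_y$ is the complexification of $K_y$. So $y$ is stable.
\end{proof}

\subsection{} From now on we assume $X_\lambda^{\sst}\neq\emptyset$. We fix $k$ and $y$ as in Lemma \ref{aux}, and put $p=n+k$ and $X=\B^n\times\B^k$. We extend $\lambda$ by zeros to a $p$-tuple, and write ${\rm pr}:X\to X_\lambda$ for the projection.

\begin{lemma}\label{perturb}
There is an open subset $U\subset X$ as in \ref{U} such that

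a) ${\rm pr}(U)\subset X_\lambda^{\sst}$,

b) $(x,y)\in U$ for every $x\in\B^n$ with image in $X_\lambda^{\sst}$.
\end{lemma}

\begin{proof}
Let $\tau=(0,\ldots,0,\rho,\ldots,\rho)$, with $n$ zeros. Choose a regular dominant $p$-tuple $\kappa$ on which none of the forms $\ell$ of \ref{HM} vanishes. For a large integer $a$ put
\begin{equation*}
\theta=a^2\lambda+a\tau+\kappa\ .
\end{equation*}
For each form $\ell$, the number $\ell(\theta)$ is non-zero and has the sign of the first non-zero term among $\ell(\lambda)$, $\ell(\tau)$, $\ell(\kappa)$. Let $U$ be the semistable locus of $\L_\theta$. It follows that all points of $U$ are stable and that a) holds. For $(x,y)$ as in b), each form attached to this point satisfies $\ell(\lambda)\leq 0$ and $\ell(\tau)<0$, hence $\ell(\theta)<0$.
\end{proof}

By a) and b), we obtain a surjective morphism of normal projective varieties
\begin{equation*}
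\varphi:M=U/G\longrightarrow M_\lambda\ .
\end{equation*}

\begin{lemma}\label{extend}
a) We have $\varphi_*\O_M=\O_{M_\lambda}$.

b) For $m\geq 1$, the pullback $H^0(X_\lambda,\L_\lambda^m)^G\to H^0(U,{\rm pr}^*\L_\lambda^m)^G$ is bijective.
\end{lemma}

\begin{proof}
For a) it is enough to show that $\C(M_\lambda)$ is algebraically closed in $\C(X)$. Let $\Spec R$ be a non-empty affine open subset of $M_\lambda$, with inverse image $X'$ in ${\rm pr}^{-1}(X^{\sst}_\lambda)$. Since ${\rm pr}$ is proper with connected fibers, $H^0(X',\O)^G=R$. Let $f\in\C(X)$ be algebraic over $R$. After multiplying by a non-zero element of $R$, we may assume that $f$ is integral over $R$. Then $f$ is regular on $X'$, because $X'$ is normal. It is invariant, because it has only finitely many translates and $G$ is connected. So $f\in R$.

For b), choose $N$ so divisible that $\L_\lambda^{mN}$ descends to a line bundle on $M_\lambda$ whose space of sections is $H^0(X_\lambda,\L_\lambda^{mN})^G$. Let $t$ be an invariant section of ${\rm pr}^*\L^m_\lambda$ on $U$. By a) and the projection formula, $t^N$ extends to $X$. Since $X$ is normal, $t$ extends to $X$ as well. It then comes from $X_\lambda$. Injectivity is clear.
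\end{proof}

\subsection{} We prove Theorem \ref{C}. By complete reducibility, an invariant linear form on $K(N\lambda,u)$ extends to an invariant linear form on $V(N\lambda)$. Therefore
\begin{equation}\label{Kinv}
K(N\lambda,u)^G\neq 0\iff\text{some element of $H^0(X_\lambda,\L_\lambda^N)^G$ is not zero on $Z_u$}\ .
\end{equation}
So, by hypothesis, some point of $Z_u$ has semistable image in $X_\lambda$. By Lemma \ref{perturb} b), the set $U$ meets
\begin{equation*}
Z_u\times\B^k=X_{\leq w}\ ,\qquad w=(u_1,\ldots,u_{n-1},w_0,\ldots,w_0)\ .
\end{equation*}
Let $O\subset X_{\leq w}\cap U$ be an orbit as in Proposition \ref{vertex}. Let $x$ be a point of the unique closed orbit in the closure of ${\rm pr}(O)$ in $X_\lambda^{\sst}$. It lies in the image of $Z_u$, since this image is closed. The orbits ${\rm pr}(O)$ and $Gx$ have the same image in $M_\lambda$, so an invariant section vanishes on one if and only if it vanishes on the other. By Lemma \ref{extend} b) and Proposition \ref{nogaps}, applied to ${\rm pr}^*\L_\lambda$, we conclude that
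\begin{equation*}
\Gamma_x=\{m\geq 0\mid\text{some element of $H^0(X_\lambda,\L_\lambda^m)^G$ does not vanish at $x$}\}
\end{equation*}
is equal to $d\,\Z_{\geq 0}$ for some $d\geq 1$.

Let $e$ be the order of the character by which $G_x$ acts on the fiber of $\L_\lambda$ at $x$. We have to show that $d=e$. It is clear that $e$ divides $d$. Conversely, let $t$ be an invariant section of $\L_\lambda^d$ with $t(x)\neq 0$. The open set $\{t\neq 0\}$ is affine, and $Gx$ is closed in it. The bundle $\L_\lambda^e$ has a nowhere vanishing invariant section on $Gx$. Since $G$ is reductive, it extends to an invariant section $t'$ on $\{t\neq 0\}$. For large $a$, the product $t't^a$ extends to $X_\lambda$. Hence $e+ad\in\Gamma_x$, and $d$ divides $e$. This proves Theorem \ref{C}.

If $\L_\lambda$ descends, then $e=1$. Taking $u=(w_0,\ldots,w_0)$ we obtain Theorem \ref{A}.\qed

\subsection{} We prove Theorem \ref{B}. By [BGLM], a projective GIT quotient of a variety of Fano type is of Fano type. So there is a klt boundary $\Delta$ on $M_\lambda$ with $-(K_{M_\lambda}+\Delta)$ ample. Let $\A$ be a nef line bundle on $M_\lambda$. By the base point free theorem ([Ko-M], Thm.~3.3), $\A^m$ is generated by its sections for {\it all} large $m$.

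Let $\L$ be the pullback of $\A$ to $U$, and let $O$ be given by Proposition \ref{vertex} with $w=(w_0,\ldots,w_0)$. The semigroup $\Gamma$ of Proposition \ref{nogaps} contains all large integers, so it contains $1$. By Lemma \ref{extend} a),
\begin{equation*}
H^0(M_\lambda,\A)=H^0(M,\varphi^*\A)=H^0(U,\L)^G\neq 0\ .
\end{equation*}
This proves Theorem \ref{B}.\qed

\section{Stabilizers and saturation factors}\label{stab}

In this section and the next, $G$ is simple, with root system $\Phi$.

\subsection{} Put $\alpha_0=-\ti\alpha$. For $s\in T$ let $\Phi_s=\{\alpha\in\Phi\mid\alpha(s)=1\}$ be the root system of the connected centralizer of $s$. By the theory of Borel and de Siebenthal, $\Phi_s$ is conjugate under $W$ to the subsystem with basis $\{\alpha_j\}_{j\in J}$, for a proper subset $J\subset\{0,\ldots,r\}$, and each such subsystem occurs, cf.~[M-S]. The lattice $Q$ is generated by $\alpha_0,\ldots,\alpha_r$, subject to the single relation $\sum m_j\alpha_j=0$. Hence
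\begin{equation}\label{tors}
(Q/\Z\Phi_s)_{\rm tors}\ \text{ is cyclic of order }\ \gcd(m_j\mid j\notin J)\ .
\end{equation}

\begin{prop}\label{order}
Let $x\in X_\lambda^{\sst}$, and let $e$ be the order of the character by which $G_x$ acts on the fiber of $\L_\lambda$. There are $s\in T$ and $w_1,\ldots,w_n\in W$ such that $\sigma=\sum w_i\lambda_i$ lies in $\Q\Phi_s$ and $\sigma(s)$ has order $e$. If $\sum\lambda_i\in Q$, then $e$ divides one of the $m_j$.
\end{prop}

\begin{proof}
The character $\chi$ in question has finite order, since $x$ is semistable. It is trivial on unipotent elements. So its image is generated by $\chi(s)$ for a semi-simple $s\in G_x$. After translating $x$ we may assume $s\in T$. Let $H$ be the connected centralizer of $s$.

The stabilizer of the component $x_i\in G/P_{\lambda_i}$ has a maximal torus containing $s$. This torus lies in $H$, so it is conjugate to $T$ under $H$. Thus $x_i=h_iw_iP_{\lambda_i}$ with $h_i\in H$ and $w_i\in W$. It follows that the center of $H$ fixes $x$, and that $\chi$ restricts to $-\sigma$ on it. In particular $\sigma(s)$ has order $e$. Moreover $\sigma$ is trivial on the connected center of $H$, which means that $\sigma\in\Q\Phi_s$.

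If $\sum\lambda_i\in Q$, then $\sigma\in Q$. By (\ref{tors}) we then have $m_j\sigma\in\Z\Phi_s$ for some $j$, and so $\sigma(s)^{m_j}=1$.
\end{proof}

Theorem \ref{D} a) follows from Theorem \ref{C}, Proposition \ref{order} and (\ref{Kinv}).

\subsection{} Knutson and Tao [K-T] proposed that saturation should hold at $\lambda$ if $\sum\lambda_i$ annihilates all elements of $T$ with semi-simple centralizer. We obtain their statement under the stronger hypothesis that this is so for all Weyl conjugates.

\begin{cor}\label{KT}
Suppose that, for all $w_1,\ldots,w_n\in W$, the character $\sum w_i\lambda_i$ is trivial on every element of $T$ with semi-simple centralizer. If $K(N\lambda,u)^G\neq 0$ for some $N\geq 1$, then $K(\lambda,u)^G\neq 0$.
\end{cor}

\begin{proof}
Let $x$ be as in Theorem \ref{C}, and $s$, $\sigma$ as in Proposition \ref{order}. Enlarging $J$ to a subset with $r$ elements, we find a subsystem $\Phi'$ of rank $r$ such that a basis of $\Phi_s$ is part of a basis of $\Phi'$. Every element of $T$ annihilated by $\Phi'$ has semi-simple centralizer. So $\sigma\in\Z\Phi'\cap\Q\Phi_s=\Z\Phi_s$, and $e=1$.
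\end{proof}

\begin{Remark}
The point $x$ of Theorem \ref{C} cannot be replaced by a point over a general point of $M_\lambda$. Indeed, for $G$ of type $G_2$ there are triples with $V(\lambda)^G=0$ for which both $V(2\lambda)$ and $V(3\lambda)$ have invariants [K-M1]. Over a general point of $M_\lambda$ the stabilizers then act trivially on $\L_\lambda$.
\end{Remark}

\section{Examples from Richardson varieties}\label{examples}

We now prove Theorem \ref{D} b). For $j=0$ take $\lambda=(\rho,\rho,2\rho)$ and $u=(w_0,w_0)$. So let $1\leq j\leq r$, and put $m=m_j$. Let $L$ be the standard Levi subgroup with simple roots $\alpha_i$, $i\neq j$. Choose $s\in T$ such that $\alpha_i(s)=1$ for $1\leq i\leq r$, $i\neq j$, and $\alpha_j(s)$ is a primitive $m$-th root of unity. Then $s$ centralizes $L$, and $\ti\alpha(s)=1$.

\subsection{} We first find a Richardson variety which is fixed pointwise by $s$. For $w\in W$ let $I(w)=\{\beta>0\mid w^{-1}\beta<0\}$. Let $w_L$ be the longest element of the Weyl group $W_L$. Then $I(w_Lw_0)=\Phi^+\setminus\Phi_L^+$, and this set contains $\ti\alpha$. Going through the initial segments of a reduced word for $w_Lw_0$, we find $v\in W$ and a simple root $\alpha$ such that
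\begin{equation*}
v\alpha=\ti\alpha\ ,\qquad I(vs_\alpha)=I(v)\sqcup\{\ti\alpha\}\subset\Phi^+\setminus\Phi_L^+\ .
\end{equation*}
In particular $vs_\alpha$ is the shortest element of $W_Lvs_\alpha$. The longest one is $w=w_Lvs_\alpha$. Put
\begin{equation*}
R=\overline{BwB/B}\ \cap\ \overline{B^-vB/B}\ .
\end{equation*}
By [R], this variety is irreducible, of dimension $\ell(w)-\ell(v)=|\Phi_L^+|+1$.

Let $N^-$ be the unipotent radical of $B^-$. Let $N'\subset N^-$ be the product of $N^-\cap L$ and the root subgroup $N_{-\ti\alpha}$. It is a closed $T$-stable subgroup, because $N_{-\ti\alpha}$ is central in $N^-$.

\begin{lemma}\label{rich}
The map $g\mapsto gvB$ identifies $N'$ with a dense subset of $R$ which is closed in the affine open set $vN^-B/B$. In particular, $s$ fixes $R$ pointwise.
\end{lemma}

\begin{proof}
The set $\Phi_L^+\cup\{\ti\alpha\}$ does not meet $I(v)$, so $N'\subset vN^-v^{-1}$. Hence the map is a closed immersion into $vN^-B/B$. Its image lies in $B^-vB/B$. We have $N_{-\ti\alpha}vB=vN_{-\alpha}B\subset\overline{Bvs_\alpha B}\subset\overline{BwB}$, and $\overline{BwB}$ is stable under left multiplication by $L$. So the image lies in $R$. It is dense, since $\dim N'=\dim R$. Finally, $s$ centralizes $N'$.
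\end{proof}

\subsection{} Next we choose the weights. Pick integers $a_i\geq 0$, $i\neq j$, such that $a_i+m_i$ is divisible by $m$. Then
\begin{equation*}
\ti\alpha+\sum_{i\neq j}a_i\alpha_i=m\beta\ ,
\end{equation*}
where $\beta\in Q$ has coefficient $1$ at $\alpha_j$. So $\beta(s)$ has order $m$. A monomial in the root coordinates of $N'$ has weight $m\beta$. By Lemma \ref{rich} it extends to a regular function $f$ of weight $m\beta$ on $vN^-B/B$.

The open set $vN^-B/B$ is the non-vanishing locus of the section $t_v$ of $\L(\rho)$ of weight $-v\rho$. For a large integer $c$, the product $f\,t_v^{mc}$ is therefore a section of $\L(mc\rho)$ on $\B$. It is not zero on $R$, and its weight is $-m\gamma$, where $\gamma=c\,v\rho-\beta$. For a large integer $b$, put
\begin{equation*}
\lambda=(b\rho,\ c\rho,\ b\rho-\gamma)\ ,\qquad u=(w_0v,\ w^{-1})\ .
\end{equation*}
These weights are regular dominant, and their sum $2b\rho+c(\rho-v\rho)+\beta$ lies in $Q$.

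\subsection{} Let $X'\subset\B^3$ be the open subset where $x_1$ and $x_3$ are opposite. Normalizing $(x_1,x_3)=(w_0B,B)$ gives
\begin{equation*}
X'=G\times^T\B\ ,\qquad Z_u\cap X'=G\times^TR\ .
\end{equation*}
The variety $Z_u$ is irreducible, being an iterated bundle of Schubert varieties over $\B$. So $Z_u\cap X'$ is dense in it.

Invariant sections of $\L_\lambda^N$ on $X'$ correspond to sections of $\L(Nc\rho)$ on $\B$ of weight $N(w_0\lambda_1+\lambda_3)=-N\gamma$. Thus $f\,t_v^{mc}$ gives an invariant section of $\L_\lambda^m$ on $X'$ which is not zero on $Z_u$. Increasing $b$ by $1$ multiplies this section by the $m$-th power of the invariant section of $\L(\rho)\boxtimes\O\boxtimes\L(\rho)$, whose zero locus is $\B^3\setminus X'$. For $b$ large it therefore extends to $\B^3$. By (\ref{Kinv}), we get $K(N\lambda,u)^G\neq 0$ for all positive multiples $N$ of $m$.

Conversely, $s$ fixes $(w_0B,x,B)$ for every $x\in R$. Since $R$ is connected, the scalar by which $s$ acts on the fiber of $\L_\lambda$ there does not depend on $x$. Taking $x=vB$, we find that it is the value at $s$ of
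\begin{equation*}
-(w_0\lambda_1+v\lambda_2+\lambda_3)=-\beta\ ,
\end{equation*}
a root of unity of order $m$. If $m$ does not divide $N$, every invariant section of $\L^N_\lambda$ vanishes on $G\times^TR$, and hence on $Z_u$. Then $K(N\lambda,u)^G=0$ by (\ref{Kinv}). This completes the proof of Theorem \ref{D}.\qed

\begin{thebibliography}{BGLM}

\bibitem[A1]{A1} F.\ Ambro: Ladders on Fano varieties. J. Math. Sci. (New York) {\bf 94} (1999), 1126--1135.

\bibitem[A2]{A2} F.\ Ambro: Quasi-log varieties. Proc. Steklov Inst. Math. {\bf 240} (2003), 214--233.

\bibitem[Be]{Be} P.\ Belkale: Geometric proofs of Horn and saturation conjectures. J. Algebraic Geom. {\bf 15} (2006), 133--173.

\bibitem[B-K]{BK} P.\ Belkale, S.\ Kumar: Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups. J. Algebraic Geom. {\bf 19} (2010), 199--242.

\bibitem[BGLM]{BGLM} L.\ Braun, D.\ Greb, K.\ Langlois, J.\ Moraga: Reductive quotients of klt singularities. Invent. Math. {\bf 237} (2024), 1643--1682.

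\bibitem[Br-K]{BrK} M.\ Brion, S.\ Kumar: {\sl Frobenius splitting methods in geometry and representation theory.} Progress in Mathematics {\bf 231}, Birkh\"auser, Boston (2005).

\bibitem[Bu]{Bu} N.\ Bushek: Descent of line bundles to the GIT quotients $(G/B\times G/B\times G/B)/\!/G$. Thesis, University of North Carolina at Chapel Hill (2015).

\bibitem[C]{C} C.\ W.\ Curtis: A further refinement of the Bruhat decomposition. Proc. Amer. Math. Soc. {\bf 102} (1988), 37--42.

\bibitem[De]{De} V.\ Deodhar: On some geometric aspects of Bruhat orderings. I. A finer decomposition of Bruhat cells. Invent. Math. {\bf 79} (1985), 499--511.

\bibitem[D-W]{DW} H.\ Derksen, J.\ Weyman: Semi-invariants of quivers and saturation for Littlewood-Richardson coefficients. J. Amer. Math. Soc. {\bf 13} (2000), 467--479.

\bibitem[D-N]{DN} J.-M.\ Drezet, M.\ S.\ Narasimhan: Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques. Invent. Math. {\bf 97} (1989), 53--94.

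\bibitem[G-S]{GS} A.\ Goncharov, L.\ Shen: Geometry of canonical bases and mirror symmetry. Invent. Math. {\bf 202} (2015), 487--633.

\bibitem[H-S]{HS} J.\ Hong, L.\ Shen: Tensor invariants, saturation problems, and Dynkin automorphisms. Adv. Math. {\bf 285} (2015), 629--657.

\bibitem[KLM]{KLM} M.\ Kapovich, B.\ Leeb, J.\ Millson: The generalized triangle inequalities in symmetric spaces and buildings with applications to algebra. Mem. Amer. Math. Soc. {\bf 192} (2008), no. 896.

\bibitem[K-M1]{KM1} M.\ Kapovich, J.\ Millson: Structure of the tensor product semigroup. Asian J. Math. {\bf 10} (2006), 493--539.

\bibitem[K-M2]{KM2} M.\ Kapovich, J.\ Millson: A path model for geodesics in Euclidean buildings and its applications to representation theory. Groups Geom. Dyn. {\bf 2} (2008), 405--480.

\bibitem[Ka]{Ka} Y.\ Kawamata: On effective non-vanishing and base-point-freeness. Asian J. Math. {\bf 4} (2000), 173--181.

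\bibitem[K-N]{KN} G.\ Kempf, L.\ Ness: The length of vectors in representation spaces. Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. {\bf 732}, Springer-Verlag, Berlin (1979), 233--243.

\bibitem[KLS]{KLS} A.\ Knutson, T.\ Lam, D.\ Speyer: Projections of Richardson varieties. J. Reine Angew. Math. {\bf 687} (2014), 133--157.

\bibitem[K-T]{KT} A.\ Knutson, T.\ Tao: The honeycomb model of $GL_n(\C)$ tensor products. I. Proof of the saturation conjecture. J. Amer. Math. Soc. {\bf 12} (1999), 1055--1090.

\bibitem[K-K]{KK} J.\ Koll\'ar, S.\ Kov\'acs: Log canonical singularities are Du Bois. J. Amer. Math. Soc. {\bf 23} (2010), 791--813.

\bibitem[Ko-M]{KoM} J.\ Koll\'ar, S.\ Mori: {\sl Birational geometry of algebraic varieties.} Cambridge Tracts in Mathematics {\bf 134}, Cambridge University Press, Cambridge (1998).

\bibitem[Ku1]{Ku1} S.\ Kumar: Proof of the Parthasarathy-Ranga Rao-Varadarajan conjecture. Invent. Math. {\bf 93} (1988), 117--130.

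\bibitem[Ku2]{Ku2} S.\ Kumar: Descent of line bundles to GIT quotients of flag varieties by maximal torus. Transform. Groups {\bf 13} (2008), 757--771.

\bibitem[KRV]{KRV} M.\ S.\ Kushwaha, K.\ N.\ Raghavan, S.\ Viswanath: The saturation problem for refined Littlewood-Richardson coefficients. S\'em. Lothar. Combin. {\bf 85B} (2021).

\bibitem[L]{L} D.\ Luna: Slices \'etales. Bull. Soc. Math. France, M\'em. {\bf 33} (1973), 81--105.

\bibitem[M-S]{MS} G.\ McNinch, E.\ Sommers: Component groups of unipotent centralizers in good characteristic. J. Algebra {\bf 260} (2003), 323--337.

\bibitem[MFK]{MFK} D.\ Mumford, J.\ Fogarty, F.\ Kirwan: {\sl Geometric invariant theory.} Third edition. Springer-Verlag, Berlin (1994).

\bibitem[O]{O} OpenAI: Tensor saturation for even spin groups. Preprint (September 2026), github.com/openai/math.

\bibitem[PST]{PST} M.\ Pizzato, T.\ Sano, L.\ Tasin: Effective nonvanishing for Fano weighted complete intersections. Algebra Number Theory {\bf 11} (2017), 2369--2395.

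\bibitem[R]{R} R.\ W.\ Richardson: Intersections of double cosets in algebraic groups. Indag. Math. (N.S.) {\bf 3} (1992), 69--77.

\bibitem[S]{S} S.\ Sam: Symmetric quivers, invariant theory, and saturation theorems for the classical groups. Adv. Math. {\bf 229} (2012), 1104--1135.

\end{thebibliography}
\end{document}
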